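\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\FO}{\ensuremath{\mathrm{FO}}}
\newcommand{\MSO}{\ensuremath{\mathrm{MSO}}}
\newcommand{\CMSO}{\ensuremath{\mathrm{CMSO}}}
\newcommand{\PMSO}{\ensuremath{\mathrm{C_2MSO}}}
\newcommand{\BIT}{\mathrm{BIT}}
\newcommand{\Link}{\mathrm{link}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\sem}{\setminus}

\begin{document}

\title[Arithmetic in Hereditary Classes of Unbounded Clique-Width]
{Interpreting Arithmetic in Hereditary Classes of Unbounded Clique-Width, and Some Consequences}
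\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC$ be a graph class that is closed under induced subgraphs and has unbounded clique-width.
We prove that fixed formulas of monadic second-order logic with parity interpret in $\cC$ arbitrarily long initial segments of arithmetic.
The formulas use a bounded number of named vertices, and no colours or set parameters.
Two consequences follow.
First, a hereditary class is \CMSO-dependent (every \CMSO{} formula defines set systems of bounded VC dimension on it) if and only if it has bounded clique-width.
This is the converse to the \CMSO{} form of a theorem of Grohe and Tur\'an, and it removes the colours from a theorem of Courcelle and Oum.
Second, parity is not needed on hereditary classes that exclude a biclique, and so such a class is \MSO-dependent if and only if it has bounded tree-width.
\end{abstract}

\maketitle

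\section{Introduction}

Monadic second-order (\MSO) logic and its counting extension \CMSO{} behave well on graphs that resemble trees.
A basic question is whether they behave well anywhere else.
Model theory has two standard ways to make this question precise.
A class is \emph{stable} for a logic if no formula orders arbitrarily many tuples of vertices.
It is \emph{dependent} if no formula defines set systems of unbounded VC dimension.
Dependence is the more general property, and it is also the property that governs the learnability of definable sets.

For stability the answer is known.
Gajarsk\'y and Hlin\v en\'y \cite{GH} kernelized \MSO{} properties of trees of fixed height, and deduced that \MSO{} is no stronger than first-order (\FO) logic on classes of bounded shrub-depth.
They conjectured that no other hereditary class has this property.
M\"ahlmann \cite{Mah} proved their conjecture, and showed that a hereditary class is stable, for \MSO{} or for \CMSO, exactly when it has bounded shrub-depth.
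The outlook of his paper turns to dependence, where the natural candidate is clique-width.

Here one implication goes back to Grohe and Tur\'an \cite{GT}: classes of bounded clique-width are \MSO-dependent.
Paszke and Pilipczuk \cite{PP} extended it to \CMSO, with optimal bounds.
The converse has been available only under extra assumptions, such as closure under all subgraphs \cite{GT} or the freedom to colour the graphs.
The coloured version follows from the theorem of Courcelle and Oum \cite{CO} that every class of unbounded clique-width transduces all grids in \PMSO, that is, in \MSO{} with parity (see also \cite{PP}).

The colours do matter.
The $1$-subdivided cliques have unbounded clique-width, but they are so symmetric that they are \CMSO-dependent.
The question is thus whether deleting vertices can always do the work of colouring them.
For \FO{} logic it can \cite{BL}, and the proof in \cite{DMT} goes through an explicit list of induced obstructions, as does the proof in \cite{Mah}.
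No such list is known for clique-width.
There are uncountably many minimal hereditary classes of unbounded clique-width \cite{BrC}, and even sparse classes of unbounded width need not contain induced subdivisions of large walls or their line graphs \cite{ST}.
The closest earlier results concern special families.
Dawar and Sankaran \cite{DS} interpret grids in the known minimal classes, and Duron, M\"ahlmann and Toru\'nczyk \cite{DuMT} bound the clique-width of hereditary classes that are well-quasi-ordered with two labels.

Our main result (Theorem~\ref{thm:main}) covers all hereditary classes.
If such a class has unbounded clique-width, then \PMSO{} interprets arithmetic in its uncoloured graphs, with only a bounded number of vertices named.
Consequently (Corollary~\ref{cor:dep}), for every hereditary class $\cC$,
\[
\cC\text{ is \CMSO-dependent}\quad\Longleftrightarrow\quad\cC\text{ has bounded clique-width}.
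\]
The proof uses no grid theorem.
It rests on the observation that a formula may guess a highly non-canonical structure, provided that it uses the structure only to compute a number which does not depend on the guess.
We show that vertex-minimal graphs of large clique-width carry such numbers.
Either these numbers take many values, which gives arithmetic, or the graphs contain an explicit induced pattern which we call a book.

Parity enters the proof at a single point, to express linear independence over the two-element field.
In Section~\ref{sec:sparse} we remove it for hereditary classes that exclude a biclique as a subgraph (Theorem~\ref{thm:sparse}).
This extends the converse of Grohe and Tur\'an from monotone classes to all sparse hereditary ones.
We do not remove parity in general.
Doing so would imply Seese's conjecture \cite{See} (Conjecture~\ref{conj:mso}).

\section{Preliminaries}

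Graphs are finite and simple, except for one ultraproduct in Section~\ref{sub:find}.
A class is \emph{hereditary} if it is closed under induced subgraphs.
We write $N(v)$ for the neighbourhood of $v$, and $X+v$ for $X\cup\{v\}$.
Two vertices are \emph{twins} if they have the same neighbours among the remaining vertices.

By \MSO{} we mean the logic with quantifiers over vertices and vertex sets.
\CMSO{} adds the predicates $|X|\equiv a\pmod b$, and \PMSO{} adds only those with $b=2$.
Let $L$ be one of these logics.

\begin{defi}[Dependence]
Let $\phi(\bar x;\bar y)$ be a formula whose free variables are vertex variables.
It \emph{shatters} a set $B$ of tuples in a graph $G$ if every subset of $B$ equals $\{\bar a\in B: G\models\phi(\bar a;\bar b)\}$ for some $\bar b$.
Its \emph{VC dimension} on a class $\cC$ is the supremum of the sizes of the sets it shatters in graphs of $\cC$.
The class $\cC$ is \emph{$L$-dependent} if every such $L$-formula has finite VC dimension on $\cC$.
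\end{defi}

Let $\BIT(i,j)$ say that the $i$-th least significant binary digit of $j$ is $1$.
We view $+$ and $\times$ as ternary relations.

\begin{defi}[Interpreting arithmetic]\label{def:arith}
A class $\cC$ \emph{$L$-interprets arithmetic} if there are $L$-formulas $\nu,\eta_=,\eta_+,\eta_\times,\eta_\BIT$, with additional free \emph{vertex} variables $\bar z$, such that the following holds for infinitely many $m$.
There are $G\in\cC$, values for $\bar z$, and a map from the vertex set defined by $\nu$ onto $\{1,\dots,m\}$, such that the four formulas $\eta$ define on this set the preimages of $=,+,\times$ and $\BIT$.
\end{defi}

In this situation $\eta_\BIT$ shatters $\lfloor\log_2m\rfloor$ vertices, and so $\cC$ is not $L$-dependent.
Moreover, naming two more vertices lets us interpret any finite graph, since one number can give its order and another its adjacency matrix.
We obtain arithmetic from the following folklore fact.

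\begin{lem}\label{lem:arith}
In the linear order $\{0,\dots,w-1\}$ expanded by the predicate $|X|=|Y|$, the relations $+$, $\times$, $j=2^i$ and $\BIT$ are definable by \MSO{} formulas that do not depend on $w$.
\end{lem}

\begin{proof}
We have $i+j=l$ iff $i\le l$ and the intervals $[i,l)$ and $[0,j)$ have equal size.
For $i>0$, we have $ij=l$ iff some set of $j+1$ numbers starts with $0$, ends with $l$, and increases in steps of $i$.
Powers of two are defined likewise by doubling, and $\BIT$ is then first-order.
\end{proof}

Let $A$ be the adjacency matrix of $G=(V,E)$ over the two-element field $\mathbb F$, and let $A[X,Y]$ be its submatrix with rows $X$ and columns $Y$.
The \emph{cut-rank} of $X\subseteq V$ is $\rho(X)=\rank A[X,V\sem X]$.
The standard inequality
\begin{equation}\label{eq:sub}
\rank A[X_1,Y_1]+\rank A[X_2,Y_2]\ \ge\ \rank A[X_1\cap X_2,Y_1\cup Y_2]+\rank A[X_1\cup X_2,Y_1\cap Y_2]
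\end{equation}
shows that $\rho$ is submodular.
It is also symmetric, and the vertices of $X$ have at most $2^{\rho(X)}$ different neighbourhoods outside $X$.
A set $W$ is \emph{well-linked} if
\[
\rho(X)\ge\min\bigl(|X\cap W|,\,|W\sem X|\bigr)\qquad\text{for all }X\subseteq V.
\]
Subsets of well-linked sets are well-linked.
In the proof of the main theorem we need only one fact about clique-width.

\begin{thm}[Oum and Seymour {\cite[Theorem~5.2 and Proposition~6.3]{OS}}]\label{thm:OS}
The graphs of a class of unbounded clique-width contain arbitrarily large well-linked sets.
\end{thm}

For disjoint $X,Y\subseteq V$, let $\kappa(X,Y)=\min\{\rho(Z):X\subseteq Z\subseteq V\sem Y\}$.
For fixed $Y$, the function $X\mapsto\kappa(X,Y)$ is monotone, submodular, and at most $|X|$.
Hence it is the rank function of a matroid on $V\sem Y$.
The next lemma combines Oum's linking theorem \cite{Oum} with the use of parity from \cite{CO}.
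We prove it in the form that we need.

\begin{lem}\label{lem:link}
There is a \PMSO{} formula $\Link(X,Y)$ which holds for disjoint sets $X,Y$ if and only if $\kappa(X,Y)=|X|$.
\end{lem}

\begin{proof}
We claim that, for any sets $X,Y$ and any set $U$ disjoint from both,
\[
\mu(X,Y,U):=\min_{Z\subseteq U}\rank A[X\cup Z,\,Y\cup(U\sem Z)]
\ =\ \max_{P\subseteq U}\bigl(\rank A[X\cup P,\,Y\cup P]-|P|\bigr).
\]
The inequality $\ge$ holds because deleting a row or a column lowers the rank by at most one.
For $\le$ we use induction on $|U|$.
If $u\in U$, then \eqref{eq:sub} applied to two minimizers gives
\[
\mu(X,Y,U\sem\{u\})+\mu(X+u,Y+u,U\sem\{u\})\ge2\mu(X,Y,U).
\]
So either the first term is at least $\mu(X,Y,U)$ or the second exceeds it, and induction applies in both cases.

Now take $U=V\sem(X\cup Y)$.
We see that $\kappa(X,Y)=|X|$ iff the rows of $A[X\cup P,Y\cup P]$ are linearly independent for some $P\subseteq U$.
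Independence means that for every nonempty $I\subseteq X\cup P$, some vertex of $Y\cup P$ has an odd number of neighbours in $I$.
\end{proof}

\section{Unbounded Clique-Width and \CMSO}

This section is devoted to our main result.

\begin{thm}\label{thm:main}
Every hereditary graph class of unbounded clique-width \PMSO-interprets arithmetic.
\end{thm}

We first outline the proof.
\begin{enumerate}[label=(\Roman*)]
\item
We take graphs that are minimal subject to containing a large well-linked set $T$.
The set $T$ gives a matroid on the vertices, whose rank function we call the tangle rank.
By minimality, every large well-linked set gives the same small values of this function.
\item
A formula can therefore guess an ordered well-linked set and use it as a ruler to measure tangle ranks.
If some definable distance or height, measured in this way, takes many values, then we have arithmetic.
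\item
Induced subgraphs with many parallel pages, called books, also give arithmetic.
\item
If all the distances and heights in (II) are bounded, then we construct books, adding one type of vertex at a time.
\end{enumerate}

\subsection{Critical graphs}

\begin{defi}[Critical pair, tangle rank]
A pair $(G,T)$ is \emph{critical} of \emph{order} $k\ge1$ if $|T|=4k$, the set $T$ is well-linked in $G$, and it is not well-linked in any proper induced subgraph containing $T$.
We then also call $G$ critical.
A set $Y$ is \emph{small} if $\rho(Y)<2k$ and $|Y\cap T|<2k$.
The \emph{tangle rank} of $X\subseteq V$ is
\[
\tau(X)=\min\bigl(\{k\}\cup\{\rho(Y):X\subseteq Y,\ Y\text{ small}\}\bigr).
\]
\end{defi}

By Theorem~\ref{thm:OS}, a hereditary class of unbounded clique-width contains critical pairs of every order.
Since $T$ is well-linked, every small set $Y$ has $|Y\cap T|\le\rho(Y)$.
If $\rho(Y)<2k$, then exactly one of $Y$ and $V\sem Y$ is small.
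The function $\tau$ is a version of the tangle matroid of Geelen, Gerards, Robertson and Whittle \cite{GGRW}.

\begin{lem}\label{lem:matroid}
Let $(G,T)$ be critical of order $k$.
\begin{enumerate}[label=\alph*)]
\item $\tau$ is the rank function of a matroid on $V$, in which all $k$-subsets of $T$ are independent.
\item Every independent set of this matroid is well-linked in $G$.
\item Every flat $F$ of this matroid with $\tau(F)<k$ has $\rho(F)=\tau(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
a) The function $\tau$ is monotone.
The empty set and the singletons are small, so $\tau(\emptyset)=0$ and $\tau(\{v\})\le1$.
If two small sets have cut-rank below $k$, then their union and intersection are small.
This gives the submodular inequality for two sets of tangle rank below $k$, and the inequality is trivial when one of them has tangle rank $k$.
The claim on $T$ follows from $|Y\cap T|\le\rho(Y)$.

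b) Suppose that $W$ is independent and $\rho(X)<\min(|X\cap W|,|W\sem X|)$.
As $|W|\le k$, we may assume that $X$ is small.
Then $\tau(X\cap W)\le\rho(X)<|X\cap W|$, a contradiction.

c) Take a small set $Y\supseteq F$ with $\rho(Y)=\tau(F)$.
Then $\tau(Y)=\tau(F)$, and so $Y=F$.
\end{proof}

From now on, ``independent'', ``flat'' and the closure $\cl$ refer to this matroid.
The next lemma shows that large well-linked sets agree with $T$ on the cuts of low rank.
Chains of minimum cuts are used in a related way by Lee and Oum \cite{LO}.
Put $f(r)=2^{8(r+1)^2}$.

\begin{lem}\label{lem:unique}
Let $(G,T)$ be critical of order $k$, let $r<2k$, and let $W$ be any well-linked set of $G$ with $|W|\ge f(r)$.
Then a set $X$ with $\rho(X)\le r$ is small if and only if $|X\cap W|\le r$.
\end{lem}

\begin{proof}
Exactly one of $X$ and $V\sem X$ is small, and $|W|>2r$.
So it suffices to assume that $X$ is small and prove $|X\cap W|\le r$.
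Note that $|X\cap T|\le r$.

Call a set $Z$ \emph{tight} if $\rho(Z)=\min(|Z\cap T|,|T\sem Z|)$.
By criticality, for every $v\notin T$ there is a set $Z_v\not\ni v$ whose cut-rank in $G-v$ is less than this minimum.
Putting $v$ back on either side raises the cut-rank by at most one.
Hence both $Z_v$ and $Z_v+v$ are tight.

\medskip\noindent\emph{(Boundedly many outsides)}
Write $A[X,V\sem X]=BC^{\mathsf T}$, where $B$ and $C$ have $r$ columns, and denote their row submatrices by subscripts.
For $U\subseteq X$ and $Y\subseteq V\sem X$, put $U'=X\sem U$ and $Y'=(V\sem X)\sem Y$.
The kernel of $A[U\cup Y,U'\cup Y']$ consists of the pairs $(a,b)\in\mathbb F^{U'}\times\mathbb F^{Y'}$ with
\[
A[U,U']a+B_UC_{Y'}^{\mathsf T}b=0,\qquad C_YB_{U'}^{\mathsf T}a+A[Y,Y']b=0.
\]
Consider the subspace
\[
L(Y)=\bigl\{(\alpha,C_{Y'}^{\mathsf T}b):\ \alpha\in\mathbb F^r,\ b\in\mathbb F^{Y'},\ C_Y\alpha+A[Y,Y']b=0\bigr\}\subseteq\mathbb F^{2r}.
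\]
Every element of $L(Y)$ arises from the same number $e(Y)$ of vectors $b$.
So the size of the kernel is $e(Y)$ times the number of pairs $(a,\beta)$ with $(B_{U'}^{\mathsf T}a,\beta)\in L(Y)$ and $A[U,U']a+B_U\beta=0$.
It follows that
\begin{equation}\label{eq:type}
\text{if }L(Y_1)=L(Y_2),\text{ then }\rho(U\cup Y_1)-\rho(U\cup Y_2)\text{ does not depend on }U\subseteq X.
\end{equation}
We divide the vertices $v\in X\sem T$ into groups according to $L(Z_v\sem X)$ and $Z_v\cap X\cap T$.
There are at most $2^{4r^2+r}$ groups.

\medskip\noindent\emph{(A chain for each group)}
Fix a group $\Gamma$, a vertex $v_0\in\Gamma$, and $Y=Z_{v_0}\sem X$.
Among the sets $U\subseteq X$ with $U\cap T=Z_{v_0}\cap X\cap T$, let $\mathcal U$ be the family of those that minimize $\rho(U\cup Y)$.
These are exactly the sets for which $U\cup Y$ is tight.
By submodularity, $\mathcal U$ is closed under unions and intersections.
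By \eqref{eq:type}, it contains $Z_v\cap X$ and $(Z_v\cap X)+v$ for every $v\in\Gamma$.

Let $U_0\subsetneq\dots\subsetneq U_p$ be a maximal chain in $\mathcal U$.
Each $v\in\Gamma$ lies in some $U_{j+1}\sem U_j$.
Both $U_j\cup(Z_v\cap U_{j+1})$ and this set plus $v$ belong to $\mathcal U$, so maximality gives $U_{j+1}=U_j+v$.
Thus the chain takes in the vertices of $\Gamma$ one at a time.

For $U\in\mathcal U$ and $Z=U\cup Y$, tightness of $Z$ and well-linkedness of $T$ give $\rho(Z\cup X)\ge\rho(Z)-r$.
Hence
\[
\rho(U)=\rho(Z\cap X)\le\rho(Z)+\rho(X)-\rho(Z\cup X)\le2r.
\]
If $|\Gamma\cap W|\ge4r+2$, then some $U_j$ would have $2r+1$ vertices of $W$ on each side, which is impossible.
Therefore $|X\cap W|\le r+(4r+1)2^{4r^2+r}<f(r)-r$.
So $|W\sem X|>r$, and well-linkedness of $W$ yields $|X\cap W|\le r$.
\end{proof}

\subsection{Measuring the tangle rank}

An \FO{} formula $\delta(u,v,\bar z)$, together with values for $\bar z$, defines a digraph on the vertices of a graph.

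\begin{defi}[Short formula]\label{def:short}
The formula $\delta$ is \emph{short} on $\cC$ if there is an integer $b$ such that, for every critical pair $(G,T)$ with $G\in\cC$ and all values for $\bar z$, the resulting digraph $D$ satisfies the following.
\begin{enumerate}[label=\roman*.]
\item If $t$ is reachable from $s$ in $D$, then some directed path from $s$ to $t$ has tangle rank at most $b$.
\item If $D$ is a strict partial order, then every chain of $D$ has tangle rank at most $b$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:long}
If some \FO{} formula is not short on $\cC$, then $\cC$ \PMSO-interprets arithmetic.
The graphs $G$ in Definition~\ref{def:arith} can be taken to be critical.
\end{prop}

\begin{proof}
One of the conditions (i) and (ii) fails for every $b$.
Given $m$, take a critical pair $(G,T)$ and a digraph $D$ violating it for $b=f(m)$.
The order $k$ of the pair then exceeds $f(m)$.
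We define a function $d$ on $V$ that takes all the values $1,\dots,m$, and a definably ordered set $Q$ with $\tau(Q)>f(m)$.

Suppose that (i) fails for $s$ and $t$, and name the vertex $s$.
Let $d(x)$ be the least tangle rank of a directed path from $s$ to $x$, or $\infty$ if there is none.
We have $d(s)\le1$ and $d(t)>m$, and $d$ grows by at most one along an arc.
So $d$ takes the required values.
Let $Q$ be the vertex set of a shortest directed path from $s$ to $t$.
It is linearly ordered by the \MSO{} formula ``every directed path from $s$ to $v$ inside $Q$ contains $u$''.

Suppose that (ii) fails for a chain $Q$, which is ordered by $\delta$ itself.
Let $d(x)$ be the greatest tangle rank of a chain with top element $x$.
For $1\le i\le m$, a minimal vertex $x$ with $d(x)\ge i$ has $d(x)=i$, because removing the top of a chain lowers its tangle rank by at most one.

In both cases, ``$d(x)\le i$'' is expressed by a fixed \MSO{} formula with one additional atom ``$\tau(X)\le i$''.

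\medskip\noindent\emph{(Rulers)}
A \emph{ruler} is a well-linked set $W$ together with a value of the set variable $Q$ for which the above ordering formula linearly orders $W$.
By Lemma~\ref{lem:matroid}, there is a ruler with $|W|>f(m)$.
Being a ruler is expressible in \PMSO, since $W$ is well-linked iff $\Link(X,W\sem X)$ or $\Link(W\sem X,X)$ holds for every $X\subseteq W$.
For subsets $X,Y$ of a ruler, $|X|\le|Y|$ is equivalent to $\Link(X\sem Y,Y\sem X)$.
So we may identify a ruler with $\{0,\dots,|W|-1\}$ and compute in it by Lemma~\ref{lem:arith}.
In particular, we can express that $i$ is \emph{admissible}, meaning $f(i)<|W|$.

We claim that, for every ruler and every admissible $i<k$, the inequality $\tau(X)\le i$ is equivalent to the \PMSO{} statement
\begin{equation}\label{eq:test}
\exists Y\supseteq X\ \bigl[\,|Y\cap W|\le i\ \wedge\ \neg\exists I\subseteq W\sem Y\,\bigl(|I|=i+1\wedge\Link(I,Y)\bigr)\bigr].
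\end{equation}
If $\tau(X)\le i$, then a small set $Y\supseteq X$ with $\rho(Y)\le i$ satisfies \eqref{eq:test} by Lemma~\ref{lem:unique}.
Conversely, let $Y$ satisfy \eqref{eq:test}.
Since $\kappa(\cdot,Y)$ is a matroid rank function, we get $\kappa(W\sem Y,Y)\le i$.
So there is $Z\supseteq Y$ with $\rho(Z)\le i$ and $Z\cap W=Y\cap W$.
By Lemma~\ref{lem:unique}, the set $Z$ is small, and hence $\tau(X)\le i$.

\medskip\noindent\emph{(The interpretation)}
Say that a ruler \emph{reads $i$ at $x$} if $i$ is the least admissible number for which ``$d(x)\le i$'' holds when its atom is replaced by \eqref{eq:test}.
The admissible numbers form an initial segment.
So, by the claim, if any ruler reads $i$ at $x$ and $\min(i,d(x))<k$, then $i=d(x)$.
Moreover, a ruler with $|W|>f(m)$ reads $d(x)$ at every $x$ with $d(x)\le m$.

Name a vertex $p$ with $d(p)=m$.
Let $\nu(x)$ say that some ruler reads numbers $i$ at $x$ and $j$ at $p$ with $1\le i\le j$.
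Then $\nu$ defines the set $\{x:1\le d(x)\le m\}$.
Let each formula $\eta$ say that some ruler reads, at the given vertices, numbers which are in the respective relation.
These formulas and the map $d$ satisfy Definition~\ref{def:arith}.
\end{proof}

\subsection{Books}

The $1$-subdivided cliques are too symmetric for distances to take many values.
In such cases we have to delete vertices, and the following pattern tells us which ones to keep.

\begin{defi}[Book]\label{def:book}
A \emph{$(K,n)$-book} in a graph consists of disjoint vertex sets $S,P_1,\dots,P_n$ (the \emph{spine} and the \emph{pages}), a \emph{type} $c(u)\in\{1,\dots,K\}$ for every vertex $u$ of a page, and a symmetric $0/1$ matrix $R$ of order $K$.
The \emph{flipped graph} on $P_1\cup\dots\cup P_n$ joins distinct vertices $u,v$ iff $A_{uv}\ne R(c(u),c(v))$.
We require that
\begin{enumerate}[label=\roman*.]
\item every page contains all $K$ types,
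\item the pages are the connected components of the flipped graph, and
\item two vertices of pages have the same neighbours in $S$ iff they have the same type.
\end{enumerate}
A class \emph{has large books} if there are arbitrarily large $K$ such that, for every $n$, some graph of the class contains a $(K,n)$-book.
\end{defi}

Books are related to the flipped unions of paths in \cite{Mah} and to the patterns in \cite{BrC,DuMT}.
Their pages, however, may be arbitrarily large and need not be isomorphic.

\begin{exa}\label{ex:book}
Let $K\ge2$, and subdivide every edge of the biclique $K_{K,n}$ at least once.
The result is a $(K+1,n)$-book with $R=0$, whose spine is the side of size $K$ and whose pages are subdivided stars.
If every edge is subdivided exactly once, we may also turn the branch vertices, or the subdividing vertices, or both, into cliques.
The graph remains a $(K+1,n)$-book for a suitable $R$.
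\end{exa}

\begin{prop}\label{prop:book}
Every hereditary class with large books \MSO-interprets arithmetic.
\end{prop}

\begin{proof}
We undo the flips by means of twins, an idea from \cite{DMT,Mah}.
Take a $(K,5K\cdot K!)$-book with $K\ge4$.
Enumerate each page so that all initial segments are connected in the flipped graph, and record the order in which the types first appear.
Some $5K$ pages give the same order, say $1,2,\dots,K$.
We choose the following from these pages, using a different page for each item:
\begin{itemize}
\item three single vertices of every type, called \emph{markers};
\item one \emph{piece} with the set of types $\{1,\dots,j\}$ for each $2\le j<K$, and $K$ pieces with all the types.
\end{itemize}
Each piece is inclusion-minimal among the subsets of its page that are connected in the flipped graph and have the prescribed set of types.

The \emph{pattern} of a spine vertex is the set of types adjacent to it.
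The pattern of a type $\gamma$, and of every vertex of this type, is $\{\gamma':R(\gamma,\gamma')=1\}$.
Let $S'\subseteq S$ contain one vertex for each pattern that occurs in $S$ and is not the pattern of a type.
By (iii) and the symmetry of $R$, two distinct types differ in their patterns or in their neighbours in $S'$.

Let $H$ be the subgraph induced by the markers, the pieces and $S'$.
It belongs to the class.
A vertex of $H$ is adjacent to a marker, other than itself, iff its pattern contains the type of the marker.

We claim that exactly the markers have twins in $H$.
Markers of the same type are twins.
Conversely, let $x,y$ be twins.
They have the same pattern, since there are three markers of each type.
So neither lies in $S'$, and they have the same type.
Hence they are twins in the flipped graph restricted to $H$, too.
Suppose that $x$ lies in a piece.
It has a neighbour there in the flipped graph, so $y$ lies in the same piece.
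But then $y$ can be removed from the piece, contrary to minimality.

The set $M$ of markers is therefore \FO-definable in $H$.
A vertex $x\notin M$ lies in a piece iff some marker $x'$ has the same neighbours in $M\sem\{x'\}$ as $x$, that is, the same pattern.
For such $x$ and $x'$, another vertex $y$ of a piece is adjacent to $x$ in the flipped graph iff it is adjacent in $H$ to exactly one of $x,x'$.
So the individual pieces are \MSO-definable as connected components.
Two vertices of pieces have the same type iff they have the same neighbours in $M\cup S'$.

The types $3,\dots,K$ are those missing from some piece.
Among them, $\gamma\le\gamma'$ iff every piece containing $\gamma'$ contains $\gamma$.
Two sets of types have equal size iff they have systems of representatives $U$ and $U'$ such that each piece either avoids $U\cup U'$ or contains exactly one vertex of $U$ and exactly one of $U'$.
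(The $K$ pieces with all types provide such systems.)
Lemma~\ref{lem:arith} now interprets arithmetic with $m=K-3$, without any named vertices.
\end{proof}

\subsection{Finding books}\label{sub:find}

The following proposition, together with Propositions~\ref{prop:long} and~\ref{prop:book}, proves Theorem~\ref{thm:main}.

\begin{prop}\label{prop:find}
Let $\cC$ be a hereditary class of unbounded clique-width.
If every \FO{} formula is short on $\cC$, then $\cC$ has large books.
\end{prop}

We assume its hypotheses for the rest of this section.
A hereditary class on which the edge relation has infinite VC dimension contains all bipartite graphs, all their complements, or all split graphs \cite{BLLPT}.
It then has large books by Example~\ref{ex:book}.
So we may also assume that the edge relation has VC dimension at most $h$ on $\cC$.

For every $k$, fix a critical pair $(G_k,T_k)$ of order $k$ with $G_k\in\cC$.
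Let $(G,T)$ be their ultraproduct along a non-principal ultrafilter, and $V$ its vertex set.
An \emph{internal} set or path is an ultraproduct of sets or paths in the graphs $G_k$.
Finite sets are internal.
The words ``path'', ``reachable'' and ``connected'' have their internal meaning.
The functions $\rho$ and $\tau$ extend to internal sets as limits along the ultrafilter, with values in $\mathbb N\cup\{\infty\}$.
By \L o\'s's theorem, the bounds of Definition~\ref{def:short} hold in $G$, and so do the following facts.
\begin{itemize}
\item $T$ is infinite, all its finite subsets are independent, and $\min(|X\cap T|,|T\sem X|)\le\rho(X)$ for internal $X$ of finite cut-rank.
\item If $\tau(X)$ is finite, then $\cl(X)$ is internal and $\rho(\cl(X))=\tau(X)$.
\item An internal set $X$ of finite cut-rank splits into at most $2^{\rho(X)}$ internal \emph{classes}, according to the neighbourhoods outside $X$.
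\end{itemize}
A sequence $u_1,u_2,\dots$ of distinct vertices is \emph{free} if every finite set of its terms is independent.
A set of finite tangle rank contains only finitely many terms of a free sequence.

The first lemma is Shelah's argument that an unstable dependent formula yields a definable partial order \cite{She}.

\begin{lem}\label{lem:limit}
Every free sequence has a subsequence such that each vertex of $G$ is adjacent to at most $h$ of its terms or to all but at most $h$ of them.
\end{lem}

\begin{proof}
Let $\ell=2h+2$.
An $\ell$-tuple of terms \emph{realizes} a word $\varepsilon\in\{0,1\}^\ell$ if some vertex has exactly these adjacencies to it.
By Ramsey's theorem, we may assume that all increasing $\ell$-tuples realize the same words.
Suppose that some vertex has $h+1$ neighbours and $h+1$ non-neighbours among the terms.
Then some word with exactly $h+1$ ones is realized.
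Not all such words are realized, for otherwise $h+1$ terms would be shattered.
So there is a realized word $\varepsilon$ that becomes unrealized when two consecutive letters, at positions $j$ and $j+1$, are exchanged.

Take any $n>j$.
Let $\Theta$ be the set of vertices whose adjacencies to
\[
u_1,\dots,u_{j-1},\,u_{n+1},\dots,u_{n+\ell-j-1}
\]
are given by $\varepsilon$ without these two letters.
Then the sets $N(u_a)\cap\Theta$, for $j\le a\le n$, form a strictly monotone sequence under inclusion.
So the \FO{} formula $N(x)\cap\Theta\subsetneq N(y)\cap\Theta$ defines a strict partial order with a chain of tangle rank $n-j+1$.
The formula does not depend on $n$, although the values of its $\ell-2$ parameters do.
Hence it is not short, a contradiction.
\end{proof}

The \emph{limit} of such a subsequence is the set of vertices adjacent to almost all of its terms.
It is \FO-definable with parameters, by a majority vote among the first $2h+1$ terms.
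Limits will serve as the types of our books; compare the construction of flips from indiscernible sequences in \cite{DMST}.

\begin{defi}[Array]
Let $\cL$ be a finite nonempty family of subsets of $V$, each \FO-definable with parameters.
An \emph{array with types $\cL$} is a sequence $P_1,P_2,\dots$ of disjoint internal sets of uniformly bounded tangle rank, each partitioned into nonempty internal sets $P_i^\Lambda$ for $\Lambda\in\cL$, such that the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item Every sequence with $u_i\in P_i$ for all $i$ is free.
\item For every $v\in V$ and all but finitely many $i$, a vertex of $P_i^\Lambda$ is adjacent to $v$ iff $v\in\Lambda$.
\item There is a symmetric matrix $R$ such that $A_{uv}=R(\Lambda,\Lambda')$ whenever $u\in P_i^\Lambda$, $v\in P_j^{\Lambda'}$ and $i\ne j$.
\end{enumerate}
\end{defi}

By (A2) and (A3), a vertex of type $\Lambda'$ lies in $\Lambda$ iff $R(\Lambda,\Lambda')=1$.
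So the flipped graph, defined as for books, joins a vertex $u$ of type $\Lambda$ to another vertex $v$ of the array iff $v\in N(u)\triangle\Lambda$.
We again get an array if we pass to a subsequence, or to nonempty internal subsets of the $P_i$ that all have the same set of types.

\begin{lem}\label{lem:array}
Let $Z_1,Z_2,\dots$ be internal sets of uniformly bounded tangle rank, containing distinct vertices $t_i\in Z_i\cap T$.
Let $F_0\subseteq V$ be finite.
After passing to a subsequence, there are an internal set $F\supseteq F_0$ of finite tangle rank and an array $X_1,X_2,\dots$ disjoint from $F$, such that $Z_i\subseteq F\cup X_i$ and
\begin{equation}\label{eq:core}
N(u)\cap F=\Lambda\cap F\qquad\text{for all }i\text{ and }u\in X_i^\Lambda.
\end{equation}
\end{lem}

\begin{proof}
Choose a flat $F\supseteq F_0$ of finite tangle rank, and a subsequence on which $\tau(F\cup Z_i)-\tau(F)$ is a constant $c$, so that $c$ is as small as possible.
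Then $c>0$, since $F$ contains only finitely many $t_i$.
For any $F'\supseteq F$ of finite tangle rank, submodularity and the choice of $c$ give $\tau(F'\cup Z_i)-\tau(F')=c$ for almost all $i$.
Passing to a subsequence, we may assume that this holds for every $i$ with $F'=F_i:=F\cup Z_1\cup\dots\cup Z_{i-1}$.

Put $X_i=\cl(F\cup Z_i)\sem F$.
If some $u\in X_i$ lay in $\cl(F_i)$, then submodularity would give
\[
c=\tau(F_i\cup Z_i)-\tau(F_i)\le\tau\bigl((F+u)\cup Z_i\bigr)-\tau(F+u)=c-1.
\]
So $X_i$ avoids $\cl(F_i)$, which contains $X_1,\dots,X_{i-1}$.
This proves disjointness and (A1).

We have $\tau(X_i)\le\tau(F)+c$ and $\rho(X_i)\le\rho(\cl(F\cup Z_i))+\rho(F)=2\tau(F)+c$.
So we may assume that every $X_i$ has the same number $q$ of classes.
Choose their representatives $u_i^1,\dots,u_i^q$.
By Lemma~\ref{lem:limit}, we may assume that each sequence $(u_i^\gamma)_i$ has a limit $\Lambda_\gamma$.
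Give the class of $u_i^\gamma$ the type $\Lambda_\gamma$.
Every vertex lies in at most one $X_i$, and so (A2) holds.

By Ramsey's theorem, we may also assume that the adjacency of $u_i^\gamma$ and $u_j^{\gamma'}$, for $i<j$, is a value $R(\gamma,\gamma')$ independent of $i$ and $j$.
The same value then applies between their whole classes.
The vertex $u_{h+2}^{\gamma'}$ has adjacency $R(\gamma,\gamma')$ to the first $h+1$ terms of $(u_i^\gamma)_i$, and adjacency $R(\gamma',\gamma)$ to almost all terms.
Hence $R$ is symmetric, and $R(\gamma,\gamma')=1$ iff $u_{h+2}^{\gamma'}\in\Lambda_\gamma$.
So $R(\gamma,\gamma')$ depends only on $\Lambda_\gamma$ and, by symmetry, only on $\Lambda_{\gamma'}$.
This is (A3).

Finally, $F$ has finitely many classes.
Vertices of one class of $F$ have the same neighbours in every $X_i$, and so lie in the same limits.
We apply (A2) to one vertex of each class and discard finitely many $X_i$.
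This gives \eqref{eq:core}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:find}]
Call an array \emph{connected} if every $P_i$ is connected in the flipped graph and contains a vertex $t_i\in T$.
We show by induction that, for every $K\ge1$, there is a connected array with exactly $K$ types.

This suffices.
Indeed, take a finite set $S$ on which the $K$ types have distinct traces.
By (A2), almost all $P_i$ avoid $S$ and satisfy $N(u)\cap S=\Lambda\cap S$ for $u\in P_i^\Lambda$.
Any $n$ of them form a $(K,n)$-book with spine $S$.
By \L o\'s's theorem, some $G_k$ contains a $(K,n)$-book.

For $K=1$, apply Lemma~\ref{lem:array} to singletons $Z_i=\{t_i\}\subseteq T$.
Keep infinitely many of the vertices $t_i$ that lie outside $F$ and have the same type.

Now let $(P_i)$ be a connected array with a set $\cL$ of $K$ types, and take $S$ as above.

\medskip\noindent\emph{(Short paths to a fixed set)}
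For every $u\in V$, let $\lambda(u)$ be the type $\Lambda\in\cL$ with $N(u)\cap S=\Lambda\cap S$.
If there is none, let $\lambda(u)$ be a fixed member of $\cL$.
Define a digraph $D$ by
\[
u\to v\quad\Longleftrightarrow\quad u\ne v\ \text{ and }\ v\in N(u)\triangle\lambda(u).
\]
It is \FO-definable with parameters.
Let $Y$ be the internal set of vertices from which none of $t_1,\dots,t_{K+1}$ is reachable in $D$.
No arc leaves $Y$, so the neighbourhood of $u\in Y$ outside $Y$ is $\lambda(u)\sem Y$.
Hence $\rho(Y)\le K$.
Since $|T\sem Y|>K$, we get $|Y\cap T|\le K$.

So for almost all $i$ there is a directed path $Q_i$ from $t_i$ to $\{t_1,\dots,t_{K+1}\}$.
The formula defining $D$ is short, and so we may choose these paths of uniformly bounded tangle rank.

\medskip\noindent\emph{(A larger array)}
Apply Lemma~\ref{lem:array} to $Z_i=P_i\cup Q_i$ and $F_0=S\cup\{t_1,\dots,t_{K+1}\}$.
We obtain a set $F$ and an array $(X_i)$.
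By (A1), only finitely many $P_i$ meet $F$, so we may assume $P_i\subseteq X_i$.

Every vertex of $P_i$ now has an old type and a new type.
We may assume that the same pairs of an old and a new type occur in all $P_i$.
For such a pair $(\Lambda,\Lambda')$, condition (A2) for the two arrays shows that $\Lambda$ and $\Lambda'$ contain the same vertices.
So the old and new types coincide on $P_i$, and the flipped graph on $P_i$ has not changed.

\medskip\noindent\emph{(A new type)}
The path $Q_i$ starts in $P_i$, stays in $F\cup X_i$, and ends in $F$.
Let $w_i$ be its first vertex outside $\bigcup_{\Lambda\in\cL}X_i^\Lambda$.
Consider an earlier vertex $u$ of the path, say $u\in X_i^\Lambda$.
By \eqref{eq:core} and $S\subseteq F$, we have $\lambda(u)=\Lambda$.
So the successor of $u$ lies in $N(u)\triangle\Lambda$.
By \eqref{eq:core} again, this successor is not in $F$.
Hence it lies in $X_i$ and is adjacent to $u$ in the flipped graph.

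In particular, $w_i$ lies in $X_i$ and has a type outside $\cL$, which we may assume to be the same for all $i$.
Adding to each $P_i$ the segment of $Q_i$ from $t_i$ to $w_i$ gives a connected array with $K+1$ types.
\end{proof}

\section{Consequences for VC Dimension}

We can now determine the hereditary classes that are dependent for counting \MSO{} logic.

\begin{cor}\label{cor:dep}
For every hereditary graph class $\cC$, the following are equivalent.
\begin{enumerate}[label=\alph*)]
\item $\cC$ has bounded clique-width.
\item $\cC$ is \CMSO-dependent.
\item $\cC$ is \PMSO-dependent.
\item $\cC$ does not \PMSO-interpret arithmetic.
\end{enumerate}
\end{cor}

\begin{proof}
Paszke and Pilipczuk \cite{PP} prove that, on a class of bounded clique-width, every \CMSO{} formula $\phi(\bar x;\bar y)$ has VC density at most $|\bar y|$.
In particular it has finite VC dimension, so (a) implies (b).
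Clearly (b) implies (c), and (c) implies (d) by the remark after Definition~\ref{def:arith}.
Theorem~\ref{thm:main} shows that (d) implies (a).
\end{proof}

Together with \cite{Mah}, this places both dividing lines.
A hereditary class is \CMSO-stable exactly when it has bounded shrub-depth, it is \CMSO-dependent exactly when it has bounded clique-width, and otherwise it interprets arithmetic.
Since finite VC dimension characterizes PAC learnability \cite{BEHW}, the corollary also applies to learning.
The sets defined by each \CMSO{} formula can be learned on a hereditary class, from a number of examples independent of the graph, if and only if the class has bounded clique-width.

Theorem~\ref{thm:main} also contains the theorem of Courcelle and Oum \cite{CO}.
Given any class of unbounded clique-width, we apply it to the hereditary closure.
Set parameters can then select the induced subgraph, the named vertices, and one vertex for each number, and we obtain a \PMSO{} transduction of all finite graphs.
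The original proof relies on the grid theorem for binary matroids \cite{GGW}, which is not needed here.

\section{Consequences for Plain \MSO}\label{sec:sparse}

We have used parity only in Proposition~\ref{prop:long}, and only on critical graphs.
On sparse classes these graphs can be ordered, and so parity can be defined.

\begin{thm}\label{thm:sparse}
Let $\cC$ be a hereditary class whose graphs have no subgraph $K_{s,s}$.
If $\cC$ has unbounded tree-width, then it \MSO-interprets arithmetic.
Consequently, $\cC$ is \MSO-dependent if and only if it has bounded tree-width.
\end{thm}

We use three known results.
\begin{itemize}
\item A class without a subgraph $K_{s,s}$ has bounded tree-width iff it has bounded clique-width (Gurski and Wanke \cite{GW}).
\item For all $s$ and $H$, every graph of sufficiently large average degree contains $K_{s,s}$ as a subgraph or an induced subdivision of $H$ (K\"uhn and Osthus \cite{KO}).
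\item On a class in which all subgraphs have bounded average degree, quantifiers over edge sets can be eliminated from \MSO{} formulas (Courcelle \cite{Cou}).
\end{itemize}
We also need a bound on parallel components.
As in the kernelization of \cite{GH}, the point is that one of many equivalent parts can be deleted.

\begin{lem}\label{lem:parallel}
Let $\cC$ exclude $K_{s,s}$ as a subgraph and not have large books.
There is an integer $p$ such that, for every critical pair $(G,T)$ with $G\in\cC$ and every $U\subseteq V$, at most $p$ components of $G-U$ have neighbourhood exactly $U$.
\end{lem}

\begin{proof}
There is $K_0$ such that, for each $K\ge K_0$, the number of pages in a book with $K$ types is bounded on $\cC$.
Put $r=sK_0$.
Let $S\subseteq U$ have size $\min(r,|U|)$.
Group the components in question by the set of traces $N(v)\cap S$ of their vertices $v$.
There are at most $2^{2^r}$ groups, so it suffices to bound the size of one group.

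Suppose that $|U|\ge r$ and that the group has at least $s$ components.
Then each of its traces has fewer than $s$ vertices.
The traces cover $S$, so their number $K$ satisfies $K_0\le K\le2^r$.
The components of the group are the pages of a book with $K$ types, spine $S$ and $R=0$.
Hence their number is bounded.

Suppose that $|U|<r$, so that $S=U$.
Any union of the components has cut-rank below $r$, and so fewer than $2r$ of them meet $T$.
Assume, for a contradiction, that the group has $r+1$ components $D,D_1,\dots,D_r$ that avoid $T$.
By criticality, some set $Z$ violates the well-linkedness of $T$ in $G'=G-D$.

We may assume that some $D_j$ lies entirely on one side of $Z$.
Otherwise, put $X=D_1\cup\dots\cup D_r$, and let $\rho_0$ be the cut-rank of $Z\sem(X\cup U)$ in $G'-(X\cup U)$.
Each $D_j$ is connected and split by $Z$, so $Z$ has cut-rank at least $\rho_0+r$ in $G'$.
The set $Z\sem X$ has cut-rank at most $\rho_0+|U|$ in $G'$, and we use it in place of $Z$.

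Now put $D$ on the same side as $D_j$.
This only repeats rows or columns of the matrix of the cut.
So $T$ is not well-linked in $G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $\cC$ have unbounded tree-width, and hence unbounded clique-width.
By Proposition~\ref{prop:book}, we may assume that $\cC$ does not have large books.
Then Example~\ref{ex:book} and the theorem of K\"uhn and Osthus bound the average degree on $\cC$.
As $\cC$ is hereditary, we may use quantifiers over edge sets.
By Proposition~\ref{prop:find}, some \FO{} formula is not short on $\cC$.
In view of Proposition~\ref{prop:long}, it remains to define parity in \MSO{} on the critical graphs of $\cC$.

We order such a graph $G$ by a method from \cite{BC}.
The graph is connected, since $T$ lies in one component and the other components could be deleted.
Guess a depth-first search tree of $G$.
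The subtree below a child of a vertex $u$ has all its outside neighbours on the path from the root to $u$.
Compare the children of $u$ lexicographically by these neighbourhoods.
By Lemma~\ref{lem:parallel}, at most $p$ children tie, and we break the ties by $p$ guessed vertex sets.
The preorder traversal of the tree is then an \MSO-definable linear order of $V$.

So ``$|X|$ is even'' can be replaced by the statement that some guess defines a linear order of $V$ along which the elements of $X$ split into consecutive pairs.
This statement does not depend on the guess and has no free variable besides $X$.
The last assertion of the theorem now follows from Corollary~\ref{cor:dep}.
\end{proof}

\section{Conclusions}

On hereditary classes, \CMSO{} has no middle ground between graphs of bounded clique-width and arithmetic.
The proof did not require a list of the induced obstructions to clique-width.
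Apart from books, it needed only that minimal graphs of large width carry a canonical rank function, and that this function can be measured.
We expect the same approach to work for other width measures that have a linking theorem.

The main remaining problem is the use of parity on dense classes.

\begin{conj}\label{conj:mso}
Every hereditary graph class of unbounded clique-width \MSO-interprets arithmetic.
\end{conj}

This would imply Seese's conjecture \cite{See} that a class with a decidable \MSO{} theory has bounded clique-width; see \cite{Sie} for a recent discussion.
By Propositions~\ref{prop:long}, \ref{prop:book} and~\ref{prop:find}, it would suffice to define the relation $\Link$ in \MSO{} on the critical graphs of any hereditary class without large books.

\end{document}
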